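\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\net}{\mathcal N}
\newcommand{\vx}{\mathbf x}
\DeclareMathOperator{\tr}{tr}

\title[Near neighbor search in normed spaces]{Near neighbor search in normed spaces\\ for sublogarithmic approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The search exponent $\sigma_n^\alpha(X)$ is the least $\sigma$ such that decision trees of size $n^\sigma$ answer $\alpha$--approximate near neighbor queries on $n$ points of a normed space $X$ at cost $\sqrt n$. Because expanders do not embed into low-dimensional normed spaces, polynomial size suffices in every $d$--dimensional norm with approximation $O(\log d)$. The best lower bound has been $\Omega(\log\log d)$. We close this exponential gap: for universal constants $c,C>0$ and $(\log n)^C\le d\le n^c$,
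\[
\sup_{\dim X=d}\sigma_n^\alpha(X)=d^{\,\Theta(1/\alpha)}\qquad\text{for every } C\le\alpha\le c\log d .
\]
Thus logarithmic approximation is necessary. The lower bound holds for the operator norm on matrices. It is obtained by realizing in that norm a graph which expands like Gaussian noise, has edges of length one, and has typical distance $\Omega(\log d)$.
\end{abstract}

\maketitle

\section{Introduction}

A fundamental theorem of Matou\v sek \cite{Mat96} states that some $n$--point metric spaces need dimension $n^{\Omega(1/\alpha)}$ to embed with distortion $\alpha$ into any normed space. Naor \cite{Nao17} proved that all bounded-degree expanders have this property, and Altschuler and Tikhomirov \cite{AT25} determined the optimal dimension for random regular graphs when $\alpha=\Omega(\log n)$. These obstructions have a constructive side. A well-spread set in low dimension cannot be an expander, so it can be cut. By cutting repeatedly, Andoni, Naor, Nikolov, Razenshteyn and Waingarten \cite{ANNRW18} proved:

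\begin{center}
\vspace{0.5em}
\textit{In every $d$--dimensional normed space, near neighbor queries can be answered with\\ approximation $O(\log d)$, polynomial space, and sublinearly many memory probes.}
\vspace{0.5em}
\end{center}

This is a principal algorithmic consequence of the theory of metric dimension reduction. To our knowledge, it has remained open whether $\log d$ is the right order. This article shows that it is, for search by decision trees, and determines the space required below this threshold.

\begin{definition}[Search exponent]\label{def:forest}
Let $X$ be a normed space and let $\Omega$ be its ball of radius $n$. One party holds a dataset $\vx=(x_1,\dots,x_n)\in\Omega^n$ and another holds a query $y\in\Omega$. A \emph{tree} of length $b\ge1$ is a deterministic protocol in which they exchange $b$ bits, and the transcript names an index in $[n]$. Its \emph{size} is the maximum over $\vx$ of the number of transcripts that occur as $y$ ranges over $\Omega$.

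An \emph{$\alpha$--forest} of size $S$ and cost $rb$ is a random collection of $r$ trees, each of length $b$ and size at most $S$, with the following property. Whenever $\min_i\|x_i-y\|_X\le1$, with probability at least $1/2$ some tree names an index $i$ with $\|x_i-y\|_X\le\alpha$. Denote by $\sigma_n^\alpha(X)$ the infimum of those $\sigma$ for which there is an $\alpha$--forest of size $n^\sigma$ and cost at most $\sqrt n$.
\end{definition}

For a fixed dataset, a tree is a decision tree on queries with at most $S$ leaves. Its tests are arbitrary and may depend on the entire dataset; only the bits describing them are charged. The model includes locality-sensitive hashing, its data-dependent versions, and the structures of \cite{Ind01,ANNRW18}. It is a forest version of the decision tree model in \cite{ACP08}. The previous state of knowledge is as follows.

\begin{theorem}[State of the art \cite{Ind01,ACP08,KP12,ANNRW18}]
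Fix $\varepsilon\in(0,1)$.
\begin{enumerate}
\item In every $d$--dimensional normed space, approximation $O(\varepsilon^{-2}\log d)$ is achievable with space $n^{1+\varepsilon}d^{O(1)}$ and $n^{\varepsilon}d^{O(1)}$ memory probes.
\item In $\ell_\infty^d$, approximation $O_\varepsilon(\log\log d)$ is achievable with one decision tree of size $n^{1+\varepsilon}d^{O(1)}$ and depth $(d\log n)^{O(1)}$. For such a tree, the order $\log\log d$ is necessary.
\end{enumerate}
\end{theorem}

We refer to \cite{AIR18} for a survey, and to \cite{KPS25,WZ26} for recent work on $\ell_p$ and $\ell_\infty$. We are not aware of any norm for which a lower bound beyond $\log\log d$ was known.

\begin{problem}
Determine the approximation needed for efficient near neighbor search in the worst $d$--dimensional norm. In particular, is $\ell_\infty^d$ the hardest norm?
\end{problem}

There were reasons to expect that it is. Expanders embed into $\ell_\infty^d$ as well as they do into any $d$--dimensional norm, up to the constant in the exponent \cite{Mat96,Nao17}. Thus the spectral method loses $\log d$ even in $\ell_\infty^d$, where the true answer is $\log\log d$. Moreover, approximation $(\log\log n)^{O(1)}$ is achievable in every symmetric norm of dimension $n^{o(1)}$ \cite{ANNRW17}.

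Our main result gives a negative answer and identifies the whole trade-off, up to the constant in the exponent.

\begin{theorem}\label{thm:main}
There are universal constants $c,C>0$ such that the following holds for $n$ sufficiently large. If $(\log n)^C\le d\le n^c$ and $C\le\alpha\le c\log d$, then
\[
d^{\,c/\alpha}\le\sup_{\dim X=d}\sigma_n^\alpha(X)\le d^{\,C/\alpha}.
\]
The lower bound holds for every $X$ containing the $\lfloor\sqrt d\rfloor\times\lfloor\sqrt d\rfloor$ matrices with the operator norm.
\end{theorem}

Hence polynomial size is possible in all norms if and only if $\alpha=\Omega(\log d)$. For constant approximation, the size must be exponential in a power of the dimension. The lower bound is our main contribution, and we prove it in a stronger form. Let $\mathsf S_p^m$ denote the real $m\times m$ matrices with the Schatten $p$--norm, so that $p=\infty$ is the operator norm.

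\begin{theorem}[Schatten classes]\label{thm:schatten}
Let $n$ be sufficiently large, $(\log n)^{10}\le m\le n$, $p\in[1,\infty]$ and $\alpha\ge1$. Set $m_p:=\min(m,e^p)$ and $\lambda:=m_p^{-1/(1000\alpha)}$, and suppose $\lambda\le1/2$. Then every $\alpha$--forest for $\mathsf S_p^m$ of size $S\le\exp(m^{1/5}/2)$ has cost at least
\[
\frac{n}{5\,(8nS)^{\lambda}}.
\]
\end{theorem}

So forests of polynomial size and approximation $o(\min(p,\log m))$ have cost $n^{1-o(1)}$, nearly that of a linear scan. This matches the approximation $O(p)$ obtained for Schatten classes in \cite{ANNRW18}. There is also a consequence for unrestricted data structures.

\begin{corollary}[Cell-probe bound]\label{cor:probe}
In the range of Theorem~\ref{thm:main}, let $d=m^2$. Suppose a randomized data structure with $s\ge2$ cells, each of at most $n^{1/4}$ bits, answers $\alpha$--approximate queries in $\mathsf S_\infty^m$ with $t$ probes and success probability $1/2$. Then $t\log s\ge\frac12d^{\,c/\alpha}\log n$.
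\end{corollary}

The near-linear bound of Theorem~\ref{thm:schatten} is specific to forests. We do not prove it for arbitrary cell-probe algorithms.

\subsection{Graph embeddings}
The law of a random pair $(A,B)$ can be regarded as a weighted bipartite graph. Our lower bounds come from the following embedding of such a graph. Matrix norms without a subscript are operator norms.

\begin{theorem}[A hypercontractive graph in the operator norm]\label{thm:graph}
Let $m$ be sufficiently large, let $0<\lambda\le1/2$, and let $j\ge1$ be an integer with $\lambda^{-36j}\le m$. There is a random pair $(A,B)$ of symmetric $m\times m$ matrices with the following properties.
\begin{enumerate}
\item With probability at least $1-3e^{-m/200}$, we have $\|A-B\|\le1$ and $\|A\|,\|B\|\le j$.
\item Let $B'$ have the law of $B$ and be independent of $A$. With probability at least $1-3e^{-m/200}$, at least $\lambda^{18j}m/200$ eigenvalues of $A-B'$ are no smaller than $j/12$.
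\item For all functions $f,g$ with values in $[0,1]$, and with $\delta:=\exp(-m^{1/5})$,
\begin{equation}\label{eq:hyper}
\E f(A)g(B)\le\big(\E f(A)\,\E g(B)\big)^{1/(1+\lambda)}+\delta .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Without the error $\delta$, inequality \eqref{eq:hyper} is the one satisfied by $\lambda$--correlated Gaussian vectors. In Euclidean distance, such vectors are closer than independent ones only by a factor $1+O(\lambda)$. Here the factor has order $\log m/\log(1/\lambda)$, the largest order that a spectral gap allows; see Lemma~\ref{lem:spectral}. For the spectral theory of embeddings into Schatten classes and general metric spaces, see \cite{GJXZ26,ADTT25}.
\end{remark}

\subsection{Technical overview}

\subsubsection{Existing methods}
Hypercontractivity is a standard source of near neighbor lower bounds \cite{MNP07,OWZ14,PTW10,ALRW17}. Consider why it gives only $\log\log d$ in $\ell_\infty^d$. Let $p_t$ be the probability that a given coordinate exceeds $t$. If it exceeds $t$ at one end of an edge, it exceeds $t-1$ at the other. Ignoring $\delta$ and assuming equal marginals, \eqref{eq:hyper} gives $p_t\le p_{t-1}^{1/\lambda}$. The tails are therefore doubly exponential, and $d$ coordinates reach only height $\log\log d$.

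\subsubsection{Overall approach: eigenspaces in place of coordinates}
We use matrices whose eigenvalues form a staircase, with multiplicities that decay only geometrically. This allows height $\log m$. The analog of the event that a coordinate is large is the event that a fixed vector lies near the top eigenspace. For random eigenspaces, that event has probability $e^{-\Omega(m)}$ and is absorbed by $\delta$. The staircase is a matrix counterpart of the hard distribution in \cite{ACP08}. The principle that short classical messages reveal little about a random subspace is familiar from \cite{KR11}.

\subsubsection{Interlaced blocks}
Both matrices are weighted Gram matrices of essentially the same Gaussian columns. The columns are split into atoms of geometrically growing size, and $A$ and $B$ pair up consecutive atoms in the two possible ways. Functions of $A$ are invariant under rotations within each of its pairs, and likewise for $B$. Every atom is a small part of one of its two pairs. We show that this makes the two spaces of invariant tensors almost orthogonal, and \eqref{eq:hyper} then follows from Gaussian hypercontractivity.

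\subsubsection{From expansion to search}
We stop a tree as soon as it has revealed substantial information about the planted point. Until then, \eqref{eq:hyper} compares the true query with an independent one. For an independent query, a transcript of $b$ bits reveals substantial information about only $O(b)$ points on average.

\subsection{Asymptotic notation}
Logarithms are natural, implicit constants are universal unless indicated by a subscript, and $o(\cdot)$ refers to $n\to\infty$. All functions and protocols are Borel. We write $[n]=\{1,\dots,n\}$ and $\mu(h)=\int h\,d\mu$.

\section{Preliminaries}

\subsection{Useful facts on Gaussian space}

\begin{lemma}[\cite{DS01}]\label{lem:singular}
Let $G$ be an $a\times a'$ standard Gaussian matrix with $a\ge a'$, and let $u>0$. Each of the inequalities
\[
\|G\|\le\sqrt a+\sqrt{a'}+u,\qquad s_{\min}(G)\ge\sqrt a-\sqrt{a'}-u
\]
fails with probability at most $e^{-u^2/2}$.
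\end{lemma}

Let $\mathcal V$ be a Euclidean space with the standard Gaussian measure. The Hermite expansion associates to $F\in L_2(\mathcal V)$ symmetric tensors $F_\ell\in\mathcal V^{\otimes\ell}$, $\ell\ge0$, normalized so that $\|F\|_2^2=\sum_\ell\|F_\ell\|^2$. This correspondence commutes with orthogonal transformations. If $F$ depends only on the projection onto a subspace $\mathcal W$, then $F_\ell\in\mathcal W^{\otimes\ell}$.

\begin{lemma}[Mehler, Nelson; see \cite{Jan97}]\label{lem:nelson}
Let $G,H$ be independent standard Gaussian vectors in $\mathcal V$, let $\rho,\lambda\in(0,1)$, and put $G'=\rho G+\sqrt{1-\rho^2}H$. For $F,F'\in L_2(\mathcal V)$,
\[
\E F(G)F'(G')=\sum_\ell\rho^\ell\langle F_\ell,F'_\ell\rangle,\qquad
\sum_\ell\lambda^\ell\|F_\ell\|^2\le\|F\|_{1+\lambda}^2 .
\]
\end{lemma}

\subsection{Invariant tensors}
For a perfect matching $\pi$ of $[2s]$, let $e_\pi\in(\R^a)^{\otimes2s}$ be the tensor whose entry at $(i_1,\dots,i_{2s})$ is $1$ if matched positions carry equal indices, and $0$ otherwise.

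\begin{lemma}[First fundamental theorem; see \cite{GW09}]\label{lem:fft}
The $O(a)$--invariant tensors in $(\R^a)^{\otimes2s}$ are spanned by the $e_\pi$. There are no nonzero invariant tensors of odd order.
\end{lemma}

The union of two matchings $\pi,\tau$ is a disjoint union of even cycles, where a common pair counts as a cycle of length two. Let $c(\pi,\tau)$ be the number of cycles. As is standard in Weingarten calculus \cite{CS06}, for every $\pi$ and $z>0$,
\begin{equation}\label{eq:loops}
\sum_\tau z^{c(\pi,\tau)}=z(z+2)\cdots(z+2s-2)\le z^se^{s^2/z}.
\end{equation}
Indeed, a fixed pair of $\pi$ either forms its own cycle, or is inserted in one of $2s-2$ ways into a matching of the remaining points.

\subsection{Grothendieck factorization}

\begin{lemma}[see \cite{Pis12}]\label{lem:groth}
Let $\net$ be finite, and let $\beta$ be a real bilinear form of norm at most $L$ on $\ell_\infty(\net)\times\ell_\infty(\net)$. There are probability measures $u,u'$ on $\net$ such that $|\beta(f,g)|\le2L\|f\|_{L_2(u)}\|g\|_{L_2(u')}$ for all $f,g$.
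\end{lemma}

\section{Construction of the graph}

This section proves Theorem~\ref{thm:graph}.

\medskip
{\bf Notation.} Given $m,\lambda,j$ as in the theorem, set
\[
\kappa:=\lceil16\lambda^{-4}\rceil,\qquad k:=\Big\lfloor\frac{m}{100\,\kappa^{2j}}\Big\rfloor,\qquad N:=k\sum_{t=0}^{2j-1}\kappa^t,\qquad\rho:=1-\frac1{2j^2}.
\]
Since $\kappa\le\lambda^{-9}$, we have $\kappa^{2j}\le\lambda^{-18j}\le\sqrt m$. Hence, for large $m$,
\begin{equation}\label{eq:params}
\frac{\sqrt m}{200}\le\frac{\lambda^{18j}m}{200}\le k\le N\le\frac m{100},\qquad j\le\log_2m .
\end{equation}

\begin{definition}[Atoms and blocks]
Partition $[N]$ into \emph{atoms} $I_0,\dots,I_{2j-1}$ with $|I_t|=k\kappa^t$. The \emph{$A$--blocks} and the \emph{$B$--blocks} are, respectively,
\[
I_0,\ I_1\cup I_2,\ \dots,\ I_{2j-3}\cup I_{2j-2}\qquad\text{and}\qquad I_0\cup I_1,\ I_2\cup I_3,\ \dots,\ I_{2j-2}\cup I_{2j-1}.
\]
Let $\Lambda_A$ and $\Lambda_B$ be the diagonal $N\times N$ matrices whose entries on $I_t$ are $j-\lceil t/2\rceil$ and $j-\lfloor t/2\rfloor$, respectively.
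\end{definition}

Thus $\Lambda_A$ is constant on each $A$--block and vanishes on the last atom. Similarly, $\Lambda_B$ is constant on each $B$--block. The diagonal entries of $\Lambda_B-\Lambda_A$ are $0$ or $1$.

\begin{definition}[The random pair]
Let $G,H$ be independent $m\times N$ standard Gaussian matrices, and put $G':=\rho G+\sqrt{1-\rho^2}H$. Define
\[
A:=\frac1{6m}G\Lambda_AG^{\mathsf T},\qquad B:=\frac1{6m}G'\Lambda_BG'^{\mathsf T}.
\]
\end{definition}

The small perturbation from $G$ to $G'$ serves only to damp high Hermite degrees.

\begin{lemma}[Distances]\label{lem:dist}
The pair $(A,B)$ satisfies assertions (1) and (2) of Theorem~\ref{thm:graph}.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:singular} and \eqref{eq:params}, with probability at least $1-3e^{-m/200}$ the norms of $G,H,G'$ are all at most $1.2\sqrt m$. On this event $\|A\|,\|B\|\le j$, and
\[
\|G-G'\|\le\big(1-\rho+\sqrt{1-\rho^2}\big)\,1.2\sqrt m\le\frac{1.8\sqrt m}{j}.
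\]
Comparing both matrices with $G\Lambda_BG^{\mathsf T}$ gives
\[
6m\|A-B\|\le\|G\|^2+j\|G-G'\|\big(\|G\|+\|G'\|\big)\le1.44m+4.32m\le6m .
\]

For (2), write $B'=G''\Lambda_BG''^{\mathsf T}/(6m)$ with $G''$ independent of $G$. Let $G_0$ consist of the columns of $G$ indexed by $I_0$, and let $W$ be their span, which has dimension $k$. Given $G$, the restriction of $G''^{\mathsf T}$ to $W$ is an $N\times k$ standard Gaussian matrix. By Lemma~\ref{lem:singular}, with probability at least $1-2e^{-m/200}$ every unit vector $v\in W$ satisfies $|G_0^{\mathsf T}v|\ge0.8\sqrt m$ and $|G''^{\mathsf T}v|\le0.3\sqrt m$. Then
\[
\langle v,(A-B')v\rangle\ge\frac{(0.64-0.09)\,j}{6}\ge\frac j{12}.
\]
The min--max principle and \eqref{eq:params} give the claim.
\end{proof}

The next lemma says that an invariant tensor responds to a multiplier through the average square of its entries, however large the largest entry is.

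\begin{lemma}[One block]\label{lem:block}
Let $M$ be a positive diagonal $a\times a$ matrix, and put $z:=\tr M^2/\|M\|^2$. If $1\le s\le\sqrt z/2$, then every $O(a)$--invariant $U\in(\R^a)^{\otimes2s}$ satisfies
\[
\langle U,M^{\otimes2s}U\rangle\le2\Big(\frac{\tr M^2}{a}\Big)^s\|U\|^2 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:fft}, write $U=\sum_\pi u_\pi e_\pi$. The Gram matrix $\langle e_\pi,e_\tau\rangle=a^{c(\pi,\tau)}$ has diagonal entries $a^s$. Since $z\le a$, inequality \eqref{eq:loops} bounds its off-diagonal row sums by $(e^{1/4}-1)a^s$. Hence
\[
\|U\|^2\ge(2-e^{1/4})\,a^s\sum_\pi u_\pi^2 .
\]
Next, $\langle e_\pi,M^{\otimes2s}e_\tau\rangle$ is the product of $\tr M^{q}$ over the cycles of $\pi\cup\tau$, where $q\ge2$ is the length of the cycle. As $\tr M^q\le z\|M\|^q$, this product is at most $\|M\|^{2s}z^{c(\pi,\tau)}$. By \eqref{eq:loops}, the row sums of this nonnegative symmetric matrix are at most $e^{1/4}(\tr M^2)^s$. Therefore
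\[
\langle U,M^{\otimes2s}U\rangle\le e^{1/4}(\tr M^2)^s\sum_\pi u_\pi^2 .
\]
It remains to note that $e^{1/4}/(2-e^{1/4})<2$.
\end{proof}

Let $\mathcal A_\ell\subset(\R^N)^{\otimes\ell}$ be the space of tensors that involve only coordinates in $A$--blocks and are invariant under the orthogonal group of each $A$--block. Define $\mathcal B_\ell$ in the same way from the $B$--blocks.

\begin{proposition}[Almost orthogonality]\label{prop:overlap}
If $\ell\le\sqrt k$, $U\in\mathcal A_\ell$ and $V\in\mathcal B_\ell$, then $|\langle U,V\rangle|\le\lambda^\ell\|U\|\|V\|$.
\end{proposition}

\begin{proof}
Let $D$ be the diagonal matrix equal to $\kappa^{1/8}$ on atoms of odd index and to $\kappa^{-1/8}$ on atoms of even index. Since $\langle U,V\rangle=\langle D^{\otimes\ell}U,(D^{-1})^{\otimes\ell}V\rangle$, it suffices to prove
\begin{equation}\label{eq:mult}
\|D^{\otimes\ell}U\|^2\le\lambda^\ell\|U\|^2,\qquad\|(D^{-1})^{\otimes\ell}V\|^2\le\lambda^\ell\|V\|^2 .
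\end{equation}

Let $M$ be the restriction of $D^2$ to an $A$--block, or of $D^{-2}$ to a $B$--block, and let $a$ be the size of the block. In both cases $M$ equals $\kappa^{-1/4}$ on the larger atom, and $\kappa^{1/4}$ on the smaller atom if there is one. The smaller atom occupies at most a $1/\kappa$ fraction of the block, and the largest entry of $M$ is repeated at least $k$ times. Thus
\[
\frac{\tr M^2}{a}\le\frac{\kappa^{1/2}}{\kappa}+\kappa^{-1/2}\le\frac{\lambda^2}2,\qquad\frac{\tr M^2}{\|M\|^2}\ge k .
\]
By Lemmas~\ref{lem:fft} and \ref{lem:block}, for each $q\le\ell$ the compression of $M^{\otimes q}$ to the invariant tensors of this block has norm at most $\lambda^q$.

Now decompose $\mathcal A_\ell$ according to which $A$--block occupies each of the $\ell$ tensor positions. The summands lie in mutually orthogonal subspaces, each preserved by $D^{\otimes\ell}$. Each summand is the tensor product of the spaces of invariant tensors of the individual blocks, with orders adding up to $\ell$. The compression of $(D^2)^{\otimes\ell}$ to it is the tensor product of the compressions just considered, so it has norm at most $\lambda^\ell$. This proves the first inequality in \eqref{eq:mult}. The same argument with $B$--blocks and $D^{-1}$ proves the second.
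\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
In view of Lemma~\ref{lem:dist}, it remains to prove \eqref{eq:hyper}. Write $f(A)=F(G)$ and $g(B)=F'(G')$, where $F,F'$ are functions on $\R^m\otimes\R^N$. The function $F$ ignores the last atom of columns and is invariant under rotations of the columns within each $A$--block. Hence $F_\ell\in(\R^m)^{\otimes\ell}\otimes\mathcal A_\ell$. Likewise, $F'_\ell\in(\R^m)^{\otimes\ell}\otimes\mathcal B_\ell$.

Expand in an orthonormal basis of $(\R^m)^{\otimes\ell}$. Proposition~\ref{prop:overlap} and Cauchy--Schwarz give $|\langle F_\ell,F'_\ell\rangle|\le\lambda^\ell\|F_\ell\|\|F'_\ell\|$ for $\ell\le\sqrt k$. By Lemma~\ref{lem:nelson} and Cauchy--Schwarz again,
\[
\E f(A)g(B)\le\sum_{\ell\le\sqrt k}\lambda^\ell\|F_\ell\|\|F'_\ell\|+\rho^{\sqrt k}\|F\|_2\|F'\|_2\le\|F\|_{1+\lambda}\|F'\|_{1+\lambda}+e^{-\sqrt k/(2j^2)}.
\]
As $0\le F\le1$, we have $\|F\|_{1+\lambda}\le(\E F)^{1/(1+\lambda)}$, and similarly for $F'$. By \eqref{eq:params}, the last term is at most $\exp(-m^{1/5})$ for large $m$.
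\end{proof}

\section{Lower bounds for search}

\subsection{Finding a planted point}
Let $(A,B)$ be any random pair in $\Omega$. In the \emph{planted instance}, $x_1,\dots,x_n$ are independent copies of $A$, the index $i^*$ is uniform in $[n]$, and $y$ is drawn from the conditional law of $B$ given $A=x_{i^*}$.

\begin{proposition}\label{prop:tree}
Suppose $(A,B)$ satisfies \eqref{eq:hyper} with some $\lambda,\delta>0$. On the planted instance, a tree of length $b$ and size at most $S$ names $i^*$ with probability at most
\[
\frac{2b}n(8nS)^\lambda+15\,bS\delta .
\]
\end{proposition}

\begin{proof}
Let $\PP$ be the planted distribution. Let $\QQ$ be the distribution under which $\vx$, $i^*$ and $y$ have the same marginals but are independent.

A \emph{node} is a prefix $v$ of a transcript, and a \emph{leaf} is a complete transcript. The inputs leading to $v$ form a rectangle $\mathcal D_v\times\mathcal Y_v$ of datasets and queries. Discard the nodes with $\mathcal Y_v=\emptyset$ or $\PP(\vx\in\mathcal D_v)=0$. For the others, put
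\[
w_v:=\PP(\vx\in\mathcal D_v),\qquad g_{v,i}(a):=\frac{\PP(\vx\in\mathcal D_v\mid x_i=a)}{w_v}.
\]
Say that $v$ \emph{flags} $(i,a)$ if $g_{v,i}(a)>e^2$, or if $v$ is a leaf naming $i$. The root flags nothing. Let $\mathcal F$ be the event that some prefix of the transcript flags $(i^*,x_{i^*})$. It contains the event that the tree names $i^*$.

\medskip
\emph{Step 1: $\QQ(\mathcal F)\le2b/n$.}
Fix $y$, so that the transcript $T$ is a function of $\vx$, and consider only nodes with $y\in\mathcal Y_v$. The function $\Phi(t)=t\log t-t+1$ is convex and nonnegative, and $\Phi(t)\ge t$ for $t\ge e^2$. Fix $i$ and $a$, and let $\mathcal S$ be the set of minimal nodes with $g_{v,i}(a)>e^2$. Given $x_i=a$, the transcript passes through $\mathcal S$ with probability
\[
\sum_{v\in\mathcal S}w_vg_{v,i}(a)\le\sum_{v\in\mathcal S}w_v\Phi(g_{v,i}(a))\le\sum_{\text{leaves }v}w_v\Phi(g_{v,i}(a)).
\]
The second inequality is Jensen's, since the value of $g$ at a node is the $w$--weighted average of its values at the leaves below it. The expectation of the right side over $a\sim A$ is the mutual information $I(x_i;T)$. The $x_i$ are independent, so
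\[
\sum_iI(x_i;T)\le I(\vx;T)\le b\log2 .
\]
Under $\QQ$, the tree names $i^*$ with probability $1/n$. Thus $\QQ(\mathcal F)\le(b\log2+1)/n\le2b/n$.

\medskip
\emph{Step 2: comparison of $\PP$ with $\QQ$.}
For a non-root node $v$ with parent $v^-$, let $h_{v,i}(a):=w_vg_{v,i}(a)$ if $v$ flags $(i,a)$ and no proper prefix of $v$ does. Otherwise let $h_{v,i}(a):=0$. Under $\PP$, given $i^*=i$ and $x_i$, the query is independent of the other data points. Hence
\[
\PP(\mathcal F)=\frac1n\sum_{v,i}\E\,h_{v,i}(A)\mathbf 1_{\mathcal Y_v}(B),\qquad\QQ(\mathcal F)=\frac1n\sum_{v,i}q_{v,i},
\]
where $q_{v,i}:=\E h_{v,i}(A)\cdot\PP(B\in\mathcal Y_v)$.

If $h_{v,i}(a)\ne0$, then $v^-$ does not flag $(i,a)$. Since $\mathcal D_v\subset\mathcal D_{v^-}$, it follows that
\[
h_{v,i}(a)\le w_{v^-}g_{v^-,i}(a)\le e^2w_{v^-}=:W_v .
\]
Put $\gamma:=1/(1+\lambda)$. Applying \eqref{eq:hyper} to $h_{v,i}/W_v$ and $\mathbf 1_{\mathcal Y_v}$ gives
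\[
\E\,h_{v,i}(A)\mathbf 1_{\mathcal Y_v}(B)\le q_{v,i}^{\gamma}W_v^{1-\gamma}+\delta W_v .
\]
Each dataset belongs to $\mathcal D_v$ for at most $bS$ internal nodes $v$, and each such node has at most two children. So $\sum_vW_v\le2e^2bS\le15bS$. By H\"older's inequality and Step 1,
\[
\PP(\mathcal F)\le\Big(\frac{2b}n\Big)^{\gamma}(15bS)^{1-\gamma}+15bS\delta\le\frac{2b}n(8nS)^{1-\gamma}+15bS\delta .
\]
Since $1-\gamma\le\lambda$, the proof is complete.
\end{proof}

\subsection{Lower bound for Schatten classes}

\begin{proof}[Proof of Theorem~\ref{thm:schatten}]
Put $j:=\lceil26\alpha\rceil\le27\alpha$. Then $\lambda^{-36j}\le m_p\le m$, so Theorem~\ref{thm:graph} applies. Multiply its two matrices by $m^{-1/p}$, and replace each by zero if it falls outside $\Omega$. This preserves \eqref{eq:hyper}. Consider the planted instance for the resulting pair.

Since $ne^{-m/200}=o(1)$, with probability $1-o(1)$ the event in Theorem~\ref{thm:graph}(1) holds for the planted pair, the event in (2) holds for all other data points, and no replacement occurs. Then $\|x_{i^*}-y\|_{\mathsf S_p}\le1$, while for $i\ne i^*$,
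\[
\|x_i-y\|_{\mathsf S_p}\ge\frac j{12}\Big(\frac{\lambda^{18j}}{200}\Big)^{1/p}\ge\frac j{12}\,e^{-1/2}\,200^{-1/p}>\alpha .
\]
Here we used $\lambda^{18j}\ge m_p^{-1/2}\ge e^{-p/2}$, and $p\ge\log m_p\ge1000\log2$. So $i^*$ is the only valid answer.

Consider an $\alpha$--forest of cost $rb$. We may assume $rb\le n$. By Proposition~\ref{prop:tree} and a union bound over the trees,
\[
\frac12-o(1)\le\frac{2rb}n(8nS)^\lambda+15\,nS\exp(-m^{1/5}).
\]
The last term is $o(1)$, because $S\le\exp(m^{1/5}/2)$ and $m^{1/5}\ge\log^2n$. The result follows.
\end{proof}

\section{The matching upper bound}

We follow the scheme of \cite{ANNRW18}: a spectral inequality, the minimax theorem, and multiplicative weights. To reach approximation below $\log d$, we replace their sparse cuts by tests with small bias.

\begin{proposition}\label{prop:upper}
Let $n$ be sufficiently large, $\dim X=d\le n^{1/20}$ and $\alpha\ge103$. Then $\sigma_n^\alpha(X)=O(d^{\,400/\alpha})$.
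\end{proposition}

Throughout this section, set
\[
t:=\Big\lfloor\frac{\alpha-7}{96}\Big\rfloor\ge\frac\alpha{200},\qquad\lambda:=\min\big(10^{-8},(2\sqrt d)^{-1/t}\big),\qquad R:=48t+1 .
\]
Fix a $1$--net $\net$ of $\Omega$ with $|\net|\le(3n)^d$. A pair $(x,y)\in\net^2$ is \emph{near} if $\|x-y\|_X\le3$. A \emph{ball} is a ball of radius $R$ centered in $\net$.

\subsection{Small discrepancy forces a heavy ball}
The following is a form of Naor's spectral inequality \cite{Nao17,Nao18}.

\begin{lemma}\label{lem:spectral}
Let $\pi$ be a probability measure on near pairs, with marginals $\nu,\nu'$. If $|\pi(E\times F)-\nu(E)\nu'(F)|\le\lambda$ for all $E,F\subset\net$, then some ball has $\nu$--measure at least $0.7$.
\end{lemma}

\begin{proof}
The form $\beta(f,g):=\pi(f\otimes g)-\nu(f)\nu'(g)$ has norm at most $4\lambda$ on $\ell_\infty\times\ell_\infty$. Let $u,u'$ be given by Lemma~\ref{lem:groth}. View $\pi$ as a weighted bipartite graph without isolated vertices. Delete the left vertices with $u>100\nu$ and the right vertices with $u'>100\nu'$. This removes weight at most $0.02$. Then repeatedly delete any vertex whose degree has fallen below a tenth of its original value. This removes weight at most $0.2$.

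The remaining graph has total weight at least $0.78$. On the surviving vertices, its marginals satisfy $\nu/10\le\tilde\nu\le\nu$ and $\nu'/10\le\tilde\nu'\le\nu'$. Let $T:L_2(\tilde\nu)\to L_2(\tilde\nu')$ be its averaging operator. If $f,g$ are supported on surviving vertices and $\nu(f)=0$, then
\[
|\langle Tf,g\rangle|=|\beta(f,g)|\le8000\lambda\,\|f\|_{L_2(\tilde\nu)}\|g\|_{L_2(\tilde\nu')}.
\]
This holds on a subspace of codimension one, so the second singular value of $T$ is at most $8000\lambda\le\sqrt\lambda$. Hence the Markov operator $K:=T^*T$ has norm at most $\lambda$ on mean-zero functions. Each of its steps moves a point by at most $6$.

Normalize $\tilde\nu$ to a probability measure, let $\bar x\in\Omega$ be its mean, and put $f(x):=x-\bar x$. Pointwise, $\|f-K^tf\|_X\le6t$. By John's theorem, the norm of $X$ is within a factor $\sqrt d$ of a Euclidean norm, so
\[
\|f\|_{L_2(X)}\le6t+\sqrt d\,\lambda^t\|f\|_{L_2(X)}\le6t+\tfrac12\|f\|_{L_2(X)}.
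\]
Thus $\|f\|_{L_2(X)}\le12t$. By Chebyshev's inequality, the points within $48t$ of $\bar x$ have $\nu$--measure at least $0.78\cdot\frac{15}{16}>0.7$. They lie in one ball.
\end{proof}

\subsection{Tests with short descriptions}
Call a probability measure on $\net$ \emph{spread} if every ball has measure less than $0.6$. A \emph{test} is a pair of functions $\phi:\net\to\{-1,0,1\}$ and $\psi:\net\to\{0,1\}$.

\begin{lemma}\label{lem:test}
For every spread measure $\mu$ there is a random test such that the score
\[
s_\mu(x,y):=\E\,\phi(y)\big(\psi(x)-\mu(\psi)\big)
\]
is at least $\lambda/2$ on every near pair.
\end{lemma}

\begin{proof}
By the minimax theorem, it suffices to find, for each probability measure $\pi$ on near pairs, one test with $\pi$--average payoff at least $\lambda/2$. Let $\nu$ be the first marginal of $\pi$. If $\nu(E)-\mu(E)\ge\lambda/2$ for some $E$, take $\phi=1$ and $\psi=\mathbf 1_E$. Otherwise every ball has $\nu$--measure less than $0.7$. Lemma~\ref{lem:spectral} then gives a rectangle $E\times F$ with discrepancy greater than $\lambda$. Take $\psi=\mathbf 1_E$ and $\phi=\pm\mathbf 1_F$. Replacing $\nu(E)$ by $\mu(E)$ changes the payoff by at most $\lambda/2$.
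\end{proof}

Fix one such random test for each spread measure. Note that $|s_\mu|\le1$, and that $s_\mu(\cdot,y)$ has $\mu$--mean zero for every $y$.

\begin{lemma}\label{lem:short}
Let $\mu$ be a probability measure on $\net$ giving every ball measure less than $1/2$. There is a spread measure $\hat\mu$, described by $O(\lambda^{-2}\log^2|\net|)$ bits, such that $\mu(s_{\hat\mu}(\cdot,y))\le\lambda/8$ for all $y\in\net$.
\end{lemma}

\begin{proof}
Put $\eta:=\lambda/8$, and start with $\hat\mu$ uniform. While the conclusion fails, there is $h:\net\to[-1,1]$ with $\mu(h)-\hat\mu(h)\ge\eta$. Namely, $h$ is minus the indicator of a ball if $\hat\mu$ is not spread, and $h=s_{\hat\mu}(\cdot,y)$ otherwise. Given $\hat\mu$, it is specified by one bit and one point of $\net$.

Replace $\hat\mu$ by the probability measure proportional to $e^{\eta h}\hat\mu$. By Hoeffding's lemma, the relative entropy of $\mu$ with respect to $\hat\mu$ changes by
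\[
-\eta\mu(h)+\log\hat\mu(e^{\eta h})\le-\eta\big(\mu(h)-\hat\mu(h)\big)+\eta^2/2\le-\eta^2/2 .
\]
It starts at no more than $\log|\net|$, so there are at most $2\eta^{-2}\log|\net|$ updates. Their list describes $\hat\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Round the data and the query to $\net$. If the query was within distance $1$ of $x_{i^*}$, then $(x_{i^*},y)$ is now a near pair. Put
\[
q:=\lceil128\lambda^{-2}\log(1000/\lambda)\rceil,\qquad L:=\lceil21\lambda^{-1}\log n\rceil .
\]
The data holder keeps a set $I$ of indices, initially $[n]$, and the tree runs for at most $L$ rounds. Let $\mu$ be the empirical measure of $(x_i)_{i\in I}$. There are two kinds of round.
\begin{enumerate}
\item Some ball has $\mu$--measure at least $1/2$. The data holder sends its center $z$ and an index $i\in I$ with $x_i$ in the ball. The query holder reports whether $\|y-z\|_X\le R+3$. If so, the tree stops and names $i$. Otherwise all indices of points in the ball are deleted.
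\item No such ball exists. The data holder sends $\hat\mu$ from Lemma~\ref{lem:short}. The parties draw $q$ independent tests for $\hat\mu$ using shared randomness, and the query holder sends the $q$ values $\phi(y)$. The data holder deletes every index whose empirical score is less than $3\lambda/8$.
\end{enumerate}
If $I$ becomes empty or the rounds run out, the tree names an arbitrary index.

An index named in (1) is valid, since before rounding its distance from the query was at most $2R+5\le\alpha$. Call a round \emph{good} if the tree stops there in (1), or if $i^*$ survives and at least a $\lambda/20$ fraction of $I$ is deleted. Suppose $i^*\in I$. Then a round of the first kind is always good.

Consider a round of the second kind. By Hoeffding's inequality, an empirical score deviates from the true score by $\lambda/8$ or more, in a given direction, with probability at most $e^{-q\lambda^2/128}\le\lambda/1000$. The score of $i^*$ is at least $\lambda/2$. All scores are at least $-1$ and their mean is at most $\lambda/8$, so at least a $\lambda/10$ fraction of $I$ has score at most $\lambda/4$. By Markov's inequality, half of these indices are deleted except with probability $2\lambda/1000$. So the round is good with probability at least $1-3\lambda/1000$.

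Since $n(1-\lambda/20)^L<1$, the tree names a valid index if all its rounds are good. This has probability at least $(1-3\lambda/1000)^L\ge n^{-1/10}$. Therefore $r:=\lceil n^{1/10}\rceil$ independent trees form an $\alpha$--forest.

As $\lambda^{-1}=O(\sqrt d)$, each tree has length $O(d^{7/2}\log^3n)$, and the cost is at most $\sqrt n$. For a fixed dataset, the transcript is determined by the replies of the query holder. So the size is at most $3^{qL}=n^{O(\lambda^{-4})}$. Finally, $\lambda^{-4}=O(d^{2/t})=O(d^{\,400/\alpha})$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound follows from Proposition~\ref{prop:upper}, since $d^{1/\alpha}\ge e$ absorbs the implicit constant.

For the lower bound, let $m:=\lfloor\sqrt d\rfloor$ and $\lambda:=m^{-1/(1000\alpha)}$. For suitable $c$ and $C$, we have $m\ge(\log n)^{20}$ and $\lambda\le1/25$. A forest for $X$ restricts to a forest for any subspace, so consider an $\alpha$--forest for $\mathsf S_\infty^m$ of size $n^\sigma$ and cost at most $\sqrt n$.

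If $n^\sigma>\exp(m^{1/5}/2)$, then $\sigma\ge m^{1/10}/2\ge\lambda^{-1/2}$. Otherwise Theorem~\ref{thm:schatten} gives $(8n^{1+\sigma})^\lambda\ge\sqrt n/5$. For large $n$, this implies $\sigma\ge1/(3\lambda)-2\ge\lambda^{-1/2}$. In both cases $\sigma\ge m^{1/(2000\alpha)}\ge d^{\,c/\alpha}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:probe}]
We may assume $t\log_2s\le n^{1/8}$, since otherwise there is nothing to prove. Simulate the data structure by a protocol: the query holder sends addresses and receives the contents of cells, and finally sends the answer. This is a forest with a single tree, of cost at most $\sqrt n$ and size at most $ns^t$. By Theorem~\ref{thm:main}, $1+t\log s/\log n\ge d^{\,c/\alpha}$. Since $d^{\,c/\alpha}\ge e$, the claim follows.
\end{proof}

\bigskip
\noindent{\bf An open problem.}
Our lower bounds are unconditional, but they count communication and not running time. The following question is not addressed here.

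\begin{problem}
Under a standard hypothesis of fine-grained complexity, does near neighbor search in the $m\times m$ operator norm, with approximation $o(\log m)$ and polynomial preprocessing, require query time $n^{\Omega(1)}$ for some $m=n^{o(1)}$?
\end{problem}

\end{document}
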